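\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\bC}{\mathbb C}\newcommand{\bQ}{\mathbb Q}\newcommand{\bP}{\mathbb P}
\newcommand{\cV}{\mathcal V}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Mb}{\overline M}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\CE}{CE}\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\title[Hilbert schemes of ordered points and cusp forms]{Cohomology representations of Hilbert schemes of ordered points, and cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

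\begin{document}

\begin{abstract}
We study, degree by degree, the symmetric group representations on the cohomology and intersection cohomology of Hilbert schemes of ordered points. For a projective surface, we compute the cohomology from an explicit quadratic Lie algebra, and show that the Hodge numbers of the surface do not determine it. For intersection cohomology we prove a G\"ottsche-type formula, valid for the main component in every dimension. Its universal terms are not of Tate type: they contain the Hodge structures of all elliptic cusp forms of level one. In particular, for almost every irreducible representation of the symmetric group, the Hilbert scheme of points in the affine plane has twisted intersection cohomology in odd degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout this paper, $X$ is a smooth connected complex quasi-projective variety of dimension $d\ge 2$, with symmetric products $X^{(n)}$ and Hilbert schemes of points $X^{[n]}$. We consider the \emph{Hilbert schemes of ordered points}
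$$X^{[[n]]}:=\big(X^n\times_{X^{(n)}}X^{[n]}\big)_{\rm red},$$
with their natural actions of the symmetric groups $\Sigma_n$. The \emph{main component} $X^{\langle n\rangle}\subset X^{[[n]]}$ is the closure of the configuration space $F(X,n)$. For a surface, $X^{\langle n\rangle}=X^{[[n]]}$ is Haiman's isospectral Hilbert scheme, a normal variety \cite{Ha}.

Maxim and Sch\"urmann \cite{MS} compute the cohomology representations of the products $X^n$ in each degree, also for intersection cohomology and for twisted coefficients. For $X^{[[n]]}$ they give a plethystic formula for the alternating sum $\sum_i(-1)^i[H^i_c(X^{[[n]]})]$. We determine what becomes of this formula in individual degrees, and for (twisted) intersection cohomology. All cohomology has rational coefficients.

\subsection{Formulae in each degree}
Let $A$ be the tensor category of finite dimensional graded objects in (graded polarizable) mixed Hodge structures, with the Koszul sign rule. We regard a symmetric sequence $\cV=(\cV_n)_{n\geq 0}$ in $A$ as a functor $I\mapsto\cV(I)$ on finite sets and bijections. Algebras and Lie algebras of symmetric sequences refer to the Cauchy product $\odot$. If $\cV_0=0$, then
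$$\Sym(\cV)(I)=\bigoplus_P\ \bigotimes_{J\in P}\cV(J),$$
where $P$ runs over the set partitions of $I$. With $ch$ the Frobenius character, put
$$\mathcal P(\cV):=\sum_{n,k}ch(\cV_n^k)\,(-z)^kt^n .$$
Let $\Exp(f):=\exp(\sum_{r\ge1}\psi_r(f)/r)$, where $\psi_r$ sends $p_i,z,t$ to $p_{ir},z^r,t^r$. Let $\Log$ be its inverse, and set $f^g:=\Exp(g\Log f)$. The plethysm calculus of \cite{MS} gives $\mathcal P(\Sym\cV)=\Exp\mathcal P(\cV)$.

Let $\fg$ be the graded Lie algebra of symmetric sequences with one invariant generator $\xi_I\in\fg(I)$ for each non-empty finite set $I$, of degree $2|I|-1$ and Hodge type $(|I|-1,|I|-1)$, subject to the relations
\begin{equation}\label{rel}
\sum_{J\subset I,\ |J|=a}[\xi_J,\xi_{I\setminus J}]=0\qquad(0<a<|I|).
\end{equation}
For a graded Lie algebra $L$, we write $\CE(L)=(\Sym(L[1]),\partial)$ for its Chevalley--Eilenberg chain complex. It is graded cohomologically, so that $\partial$ has degree $+1$.

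\begin{thm}\label{tA}
Let $X$ be a surface such that $H^q_c(X)$ is pure of weight $q$ for all $q$, e.g., a projective surface. Then there is an isomorphism of symmetric sequences in $A$
\begin{equation}\label{fA}
\big(\Gr^WH_c^*(X^{[[n]]})\big)_{n\ge0}\simeq H^*\big(\CE(H_c^*(X)\otimes\fg)\big).
\end{equation}
If moreover the cup product of $H^*_c(X)$ vanishes, then
\begin{equation}\label{fA2}
\sum_{n,k}ch\big(H^k_c(X^{[[n]]})\big)(-z)^kt^n=\Big(\sum_\nu h_{|\nu|}\,z^{2|\nu|-\ell(\nu)}\,t^{|\nu|}\Big)^{P_c(X)/z}.
\end{equation}
Here $\nu$ runs over all partitions, $\ell(\nu)$ is the number of parts, $h_n$ is the complete symmetric function, and $P_c(X)=\sum_k\dim H^k_c(X)(-z)^k$.
\end{thm}

The cup product really enters (\ref{fA}), in contrast to the formula of G\"ottsche and Soergel \cite{GS} for the invariant part.

\begin{thm}\label{tB}
There are smooth projective surfaces $X$ and $X'$ with the same Hodge numbers such that $X^{[[6]]}$ and $X'^{[[6]]}$ have different Betti numbers.
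\end{thm}

For intersection cohomology, a product formula does hold, in any dimension.

\begin{thm}\label{tC}
There is a symmetric sequence $\cB$ in $A$, depending only on $d$, with $\cB_0=0$ and with $\cB_n^j$ pure of weight $j$, such that for every $X$ of dimension $d$
\begin{equation}\label{fC}
\big(\Gr^WIH_{(c)}^*(X^{\langle n\rangle})\big)_{n\ge0}\simeq\Sym\big(\Gr^WH^*_{(c)}(X)\otimes\cB\big).
\end{equation}
In particular, the generating series of the left-hand side is $\Exp\big(P_{(c)}(X)\cdot\mathcal P(\cB)\big)$.
\end{thm}

\subsection{Twisted coefficients and cusp forms}
Let $V_\mu$ be the irreducible representation attached to a partition $\mu$ of $n$. It defines a local system on $F(X,n)/\Sigma_n$, and
$$IH^*(X^{[n]},V_\mu):=\Hom_{\Sigma_n}\big(V_\mu,IH^*(X^{\langle n\rangle})\big)$$
is the intersection cohomology of the smoothable component of $X^{[n]}$ with coefficients in this local system.

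The corresponding group for $X^{(n)}$ is a Schur functor of $H^*(X)$, see \cite{MS}. For $X=\bC^2$, the Hilbert scheme is smooth and paved by affine spaces, and $H_c^*(X^{[[n]]})$ is mixed Tate by Theorem \ref{tA}. One might therefore expect $\cB$ to consist of Tate classes. Our main result says that this fails for almost all $\mu$.

For even $w\geq 4$, let $S_w$ be the Eichler--Shimura Hodge structure of cusp forms of weight $w$ for $SL_2(\mathbb Z)$ \cite{De}. It has types $(w-1,0)$ and $(0,w-1)$, and it is non-zero exactly for $w=12$ and $w\ge16$.

\begin{thm}\label{tD}
Let $\mu$ be a partition of $n$ with exactly $k$ odd parts, where $k\ge10$ and $k\ne12,13$. Put $w=2\lfloor k/2\rfloor+2$ and $j=n+k+w-13$, an odd integer. Then, for every $X$ of dimension $d\ge2$,
$$S_w\big(6-\tfrac{n+k}2\big)\quad\text{is a non-zero direct summand of}\quad\Gr^W_jIH^{j}(X^{[n]},V_\mu).$$
\end{thm}

Let us point out three special cases.
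\begin{itemize}
\item[(i)] The group $IH^{19}((\bC^2)^{[10]},sign)$ contains $S_{12}(-4)$, a Tate twist of the Hodge structure of Ramanujan's form $\Delta$.
\item[(ii)] Every $S_w$ occurs, up to a twist, already for $X=\bC^2$ and the sign representation.
\item[(iii)] The proportion of partitions of $n$ to which the theorem applies tends to $1$. Indeed, with $p$ the partition function, $p(n-14)$ of them have at least $14$ parts equal to $1$, and $p(n-14)/p(n)\to1$.
\end{itemize}
The proof also produces all holomorphic forms on the moduli spaces $\Mb_{2,n}$, $n\geq 11$, see Corollary \ref{g2}. We do not compute $\cB$ completely, and we do not know whether $n=10$ is the first case which is not of Tate type.

\subsection{Methods and related work}
Section \ref{abs} contains two abstract statements, from which the concrete results are derived in Sections \ref{conc} and \ref{cusp}.

The first is a resolution by constant sheaves on diagonals. Complexes of this shape are familiar from configuration spaces \cite{To,Ge,Kn,Pe} and from factorization algebras \cite{BD,Ho}. Our contribution is to find the Lie algebra which governs $X^{[[n]]}$. It is Koszul dual to an algebra of multi-Rees type; for Koszulness results of this kind, compare \cite{Bl}.

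The second is a consequence of the work of Kirwan \cite{Ki} and Braden \cite{Br} on torus actions. We apply it to strata defined by weighted Hilbert functions. The use of such weights to reach pointed curves goes back to Pinkham \cite{Pi}.

Theorem \ref{tC} follows the method of \cite{GS}, without semismallness. The singularities of $X^{[[n]]}$ for a surface were studied by Scala \cite{Sc}, who showed that they are not log canonical for $n\ge9$.

\section{Abstract resolutions and weight arguments}\label{abs}

\subsection{A Koszul Lie algebra}
Give $\xi_I$ the \emph{type} $(|I|)$, and add types by taking unions of partitions. The relations (\ref{rel}) are homogeneous for this grading. Hence $\fg=\bigoplus_\nu\fg_\nu$ and $\CE(\fg)=\bigoplus_\nu\CE(\fg)_\nu$, with $\fg_\nu$ in degree $2|\nu|-\ell(\nu)$. The type of a set partition is the partition formed by its block sizes.

We will \emph{evaluate} symmetric sequences on a vector space $V$, by $\cV\mapsto\bigoplus_n(\cV_n\otimes V^{\otimes n})_{\Sigma_n}$. This is an exact tensor functor, and it is faithful on $\Sigma_n$-representations if $\dim V\ge n$.

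\begin{lem}\label{kos}
Let $\nu$ be a partition of $|I|$. The cohomology of $\CE(\fg)_\nu(I)$ is one-dimensional. It is spanned by the cycle $\sum_P\prod_{J\in P}\xi_J$, where $P$ runs over the set partitions of $I$ of type $\nu$.
\end{lem}

\begin{proof}
Let $\cR(I)$ have a basis of invariant elements $b_\nu$, $\nu\vdash|I|$, and define a commutative product by $b_\nu\cdot b_{\nu'}=b_{\nu\cup\nu'}$. The evaluation of $\cR$ on $V$ is the algebra
$$\bigoplus_\nu \Sym^{|\nu|}(V)\,b_\nu\subset\Sym(V)[b_1,b_2,\dots],$$
which we grade by $\ell(\nu)$. Fix an ordered basis of $V$. The algebra is generated by the elements $ub_k$, with $u$ a weakly increasing word of length $k$ in this basis. Order these generators first by $k$, and then lexicographically.

Call a word $(u_1b_{k_1})\cdots(u_rb_{k_r})$ \emph{standard} if $k_i\le k_{i+1}$ and $\max u_i\le\min u_{i+1}$ for all $i$. Every monomial of the algebra has exactly one standard factorization, and this is its lexicographically smallest factorization. Moreover, being standard is a condition on adjacent pairs. So the standard words form a PBW basis, and the algebra is quadratic and Koszul by Priddy's theorem \cite{Pr}, \cite[Ch.~4]{PP}.

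The multiplication map from the symmetric algebra on the generators to $\cR$ sends every set partition of type $\nu$ to $b_\nu$. So the dual $\cR^*$ is spanned by the sums in the statement. For $\ell(\nu)=2$ these sums give the relations (\ref{rel}). Thus the quadratic dual of $\cR$ is the enveloping algebra of $\fg$, up to an even shift of the degrees of the generators. By Koszul duality \cite[Ch.~2]{PP}, the inclusion $\cR^*\subset\CE(\fg)$ is a quasi-isomorphism after evaluation on any $V$. Hence it is a quasi-isomorphism.
\end{proof}

\subsection{Resolution by diagonals}
For $\nu=(1^{m_1}2^{m_2}\cdots)\vdash n$, put $X^{(\nu)}=\prod_kX^{(m_k)}$. Let $\kappa_\nu:X^{(\nu)}\to X^{(n)}$ be the finite map $(D_k)_k\mapsto\sum_kkD_k$, and let
$$f_\nu:Z_\nu:=\big(X^n\times_{X^{(n)}}X^{(\nu)}\big)_{\rm red}\longrightarrow X^n.$$
For a set partition $P$ of $\{1,\dots,n\}$, let $\Delta_P\simeq X^P$ be the corresponding closed diagonal in $X^n$. Define a $\Sigma_n$-equivariant complex of sheaves on $X^n$ by
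$$\cC_\nu^{\,p}=\bigoplus_{|P|=\ell(\nu)-p}\bQ_{\Delta_P}\otimes\Big(\bigotimes_{J\in P}\fg[1](J)\Big)_\nu .$$
Here the second factor is regarded as a plain vector space, whose parity is used only for signs. The differential merges two blocks. It is the Chevalley--Eilenberg differential tensored with the restriction maps $\bQ_{\Delta_P}\to\bQ_{\Delta_{P'}}$.

\begin{prop}\label{res}
The complex $\cC_\nu$ is an equivariant resolution of $f_{\nu*}\bQ$.
\end{prop}

\begin{proof}
We have $\cC^0_\nu=\bigoplus_P\bQ_{\Delta_P}$, the sum being over $P$ of type $\nu$. The finite surjection $\bigsqcup_P\Delta_P\to Z_\nu$ gives an injection $f_{\nu*}\bQ\to\cC^0_\nu$.

Let $x\in X^n$, and let $Q$ be the set partition recording which coordinates of $x$ coincide. Then $x\in\Delta_P$ if and only if $P$ refines $Q$. So the stalk of $\cC_\nu$ at $x$ is the part of type $\nu$ of $\bigotimes_{J\in Q}\CE(\fg)(J)$. By Lemma \ref{kos}, its cohomology lies in $\cC^0_\nu$. It has a basis indexed by the families $(\nu_J\vdash|J|)_{J\in Q}$ with union $\nu$, each basis vector being the sum of all $P$ which have type $\nu_J$ on every $J$. These families are the points of $f_\nu^{-1}(x)$, and the basis vectors are the images of their characteristic functions.
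\end{proof}

\subsection{Attracting strata}
As in \cite{MS}, let $IC'_Y$ be the intersection cohomology Hodge module of an irreducible variety $Y$, shifted so that it is the constant sheaf on the smooth locus. It is pure of weight $0$. For a locally closed $i:Z\hookrightarrow Y$, Saito's theory \cite{Sa} gives:
\begin{equation}\label{wt}
H^j_c(Z,i^*IC'_Y)\ \text{has weights}\ \le j,\qquad H^j(Z,i^!IC'_Y)\ \text{has weights}\ \ge j.
\end{equation}

Now let $Y$ be normal, irreducible and quasi-projective, with commuting actions of $\mathbb G_m$ and of a finite group $G$. Suppose that $Y$ is the disjoint union of $G$-stable locally closed subsets $Y_1,\dots,Y_r$ such that:
\begin{itemize}
\item[(a)] each $Y_1\cup\dots\cup Y_a$ is closed;
\item[(b)] $Y_a=\{y:\lim_{s\to0}s\cdot y\in F_a\}$, where $F_a$ is projective and is a union of connected components of the fixed locus, and the limit map $Y_a\to F_a$ is a morphism.
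\end{itemize}

\begin{prop}\label{att}
Let $U$ be a $G$-stable open subset of some $Y_a$. Assume that $U$ is smooth, of pure codimension $c$ in $Y$, and contained in the smooth locus of $Y$. Then $W_iH^i(U)(-c)$ is a $G$-equivariant direct summand of the Hodge structure $IH^{i+2c}(Y)$.
\end{prop}

\begin{proof}
Braden's theorem \cite[Thm.~8 and (1)]{Br} says that the direct image with compact supports of $IC'_Y|_{Y_a}$ under the limit map is pure of weight $0$. As $F_a$ is projective, $H^j_c(Y_a,IC'_Y)$ is pure of weight $j$. The connecting maps for the filtration (a) therefore vanish. Polarizable pure Hodge structures with a $G$-action form a semisimple category, so
$$IH^j_c(Y)\simeq\bigoplus_aH^j_c(Y_a,IC'_Y).$$
In the exact sequence
$$H^{j-1}_c(Y_a\setminus U,IC'_Y)\to H^j_c(U)\to H^j_c(Y_a,IC'_Y)$$
the first term has weights $<j$, by (\ref{wt}). Hence $\Gr^W_jH^j_c(U)$ is a summand of $IH^j_c(Y)$. Now take $j=2\dim U-i$, and apply Poincar\'e duality on $U$ and on $Y$.
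\end{proof}

\section{The generating series. Proofs and examples}\label{conc}

\subsection{Cohomology}
\begin{proof}[Proof of Theorem \ref{tA}]
Let $\rho:X^{[n]}\to X^{(n)}$ be the Hilbert--Chow morphism. By \cite{GS}, there is an isomorphism of complexes of mixed Hodge modules
$$\rho_*\bQ\simeq\bigoplus_{\nu\vdash n}\kappa_{\nu*}\bQ\,(\ell(\nu)-n)\,[2\ell(\nu)-2n].$$
Pull it back along the $\Sigma_n$-invariant map $X^n\to X^{(n)}$. Proper base change gives an equivariant isomorphism
\begin{equation}\label{dec}
H^k_c(X^{[[n]]})\simeq\bigoplus_{\nu\vdash n}H_c^{k-2n+2\ell(\nu)}(Z_\nu)(\ell(\nu)-n).
\end{equation}

All maps in Proposition \ref{res} are rational linear combinations of pullback maps between constant sheaves. So the resolution lifts to the heart of the constructible $t$-structure on complexes of mixed Hodge modules \cite[4.6]{Sa}. We obtain an equivariant spectral sequence of mixed Hodge structures
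$$E_1^{p,q}=H^q_c(X^n,\cC^{\,p}_\nu)\Longrightarrow H^{p+q}_c(Z_\nu).$$
By the K\"unneth formula, $H_c^*(\Delta_P)=H_c^*(X)^{\otimes P}$, and restriction to a diagonal is the cup product. So $(E_1,d_1)$, with the shift and twist in (\ref{dec}), is $\CE(H_c^*(X)\otimes\fg)_\nu$. Since $E_1^{p,q}$ is pure of weight $q$, all later differentials vanish. This proves (\ref{fA}).

Next take Euler characteristics in Lemma \ref{kos}, recording types by variables $b_k$ with $\psi_r(b_k)=b_k^r$. This gives
$$\sum_\nu(-1)^{\ell(\nu)-1}ch(\fg_\nu)\,b_\nu=\Log\Big(\sum_\nu h_{|\nu|}b_\nu\Big).$$
The substitution $b_k=z^{2k-1}t^k$ commutes with the $\psi_r$, and it turns the left-hand side into $z\,\mathcal P(\fg[1])$. If the cup product vanishes, then $\partial=0$, and the generating series is $\Exp\big(P_c(X)\mathcal P(\fg[1])\big)$. This is (\ref{fA2}).
\end{proof}

\begin{example}
For $X=\bC^2$, the coefficient of $t^3$ in (\ref{fA2}) is
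$$h_3z^{12}+h_1h_2z^{10}+h_3z^8-s_{(2,1)}z^7.$$
So $H^7_c((\bC^2)^{[[3]]})=V_{(2,1)}$.
\end{example}

\subsection{Dependence on the cup product}
\begin{proof}[Proof of Theorem \ref{tB}]
Let $X$ be the blow-up at one point of an abelian surface with principal polarization $\theta$, and let $e$ be the exceptional class. Let $C\to B$ be a connected \'etale double cover of a curve of genus $2$, with involution $\iota$, and let $E$ be an elliptic curve. Let $X'$ be the blow-up at one point of $(E\times C)/(-1,\iota)$. Both surfaces have $q=2$, $p_g=1$ and $h^{1,1}=5$.

We now use complex coefficients. By Poincar\'e duality, the cohomology algebra $H$ of a projective surface is determined by the quadratic space $H^2$ and the cup product $\phi:\Lambda^2H^1\to H^2$. For $X'$, the map $\phi$ is a symplectic form times a non-zero isotropic vector, namely the class of a fibre of $X'\to B$. This determines it up to isomorphism.

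For $X$, the map $\phi$ has rank $6$. The classes $u=\theta+\sqrt2\,e$ and $f=(\theta-\sqrt2\,e)/4$ are isotropic, with $u\cdot f=1$. Write $\phi=\omega f+\omega'u+\phi^\perp$, with $\phi^\perp$ orthogonal to $u$ and $f$. Then $\omega(a,b)=\int ab\,\theta$ is symplectic. The maps
$$\phi_s=\omega f+s^4\omega'u+s^2\phi^\perp\qquad(s\in\bC)$$
define a family of algebras $H_s$, with $H_0\simeq H^*(X')$. For $s\ne0$ we have $H_s\simeq H^*(X)$, as one sees by scaling $H^1$ by $s$ and using the isometry $f\mapsto s^{-2}f$, $u\mapsto s^2u$.

By semicontinuity, the cohomology of $\CE(H_s\otimes\fg)$ can only grow at $s=0$, in each type and each isotypic component. By Theorem \ref{tA}, it suffices to show that it grows strictly in the $V_{(2,2,2)}$-isotypic part of type $(2,2,2)$.

Evaluate on a vector space $V$ of dimension $\geq 6$, and put $M=\Sym^2V$. Write $\mathbb S_\mu$ for the Schur functors. The part of $\fg$ of types $(2,\dots,2)$ is the free Lie superalgebra on the odd space $M$, modulo the relations $\Sym^4V\subset\Sym^2M$. Now $\mathbb S_{(2,2,2)}V$ does not occur in $\Sym^4V\otimes M$, so we may ignore the relations. The complex is then
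$$\Sym^3(H\otimes M)\to(H\otimes M)\otimes(H\otimes\Sym^2M)\to H\otimes\mathbb S_{(2,1)}M.$$
The module $\mathbb S_{(2,2,2)}V$ occurs exactly once in $M^{\otimes3}$, namely in $\Sym^3M$. Its multiplicity complex is therefore
$$\partial:\Sym^3H\to H\otimes H,\qquad abc\mapsto a\otimes bc\pm b\otimes ac\pm c\otimes ab,$$
with Koszul signs.

A linear form on $(H\otimes H)^4$ can be written uniquely as $x\otimes y\mapsto\int D(x)y$, with $D$ an endomorphism of $H$ of degree $0$. It vanishes on the image of $\partial$ if and only if $D$ annihilates the trilinear form $\tau(a,b,c)=\int abc$. So the cokernel of $\partial$ in degree $4$ has the same dimension as the stabilizer of $\tau$ in $\prod_iGL(H^i)$.

The form $\tau_0$ lies in the closure of the orbit of $\tau_1$. It is not in this orbit, because $\phi_0$ and $\phi_1$ have different ranks. Its stabilizer therefore has strictly larger dimension. So the rank of $\partial$ drops at $s=0$, as required.
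\end{proof}

\subsection{Intersection cohomology}
\begin{proof}[Proof of Theorem \ref{tC}]
For a non-empty finite set $I$, let $\pi:X^{\langle I\rangle}\to X^I$ be the projection, a projective morphism. Put
$$K_I=\bigoplus_i{}^p\mathcal H^i\big(\pi_*IC'_{X^{\langle I\rangle}}\big)[-i].$$
This graded Hodge module is pure of weight $0$, and it decomposes canonically by strict supports \cite{Sa}. Recall that a pure Hodge module with strict support is the intermediate extension of its restriction to any open set meeting the support. By induction on $|I|$, we construct $\cB(I)$ and isomorphisms
\begin{equation}\label{KI}
K_I\simeq\bigoplus_P\bQ_{\Delta_P}\otimes\bigotimes_{J\in P}\cB(J),
\end{equation}
compatible with bijections of $I$.

Let $P$ have at least two blocks. Let $U_P\subset X^I$ be the open set where coordinates from different blocks are distinct. Over $U_P$, the variety $X^{\langle I\rangle}$ is canonically $\prod_{J\in P}X^{\langle J\rangle}$. Hence $K_I=\boxtimes_{J\in P}K_J$ on $U_P$, compatibly with permutations \cite{MSS}. The sets $U_P$ cover the complement of the small diagonal. By induction, every strict support not contained in the small diagonal is thus some $\Delta_P$. The summand with support $\Delta_P$ agrees on $U_P$ with the corresponding term of (\ref{KI}). As $\Delta_P$ is smooth, they agree everywhere.

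It remains to identify the summand $N_I(X)$ supported in the small diagonal $X\subset X^I$. For $X=\bC^d$, the centre of mass splits off a factor $\bC^d$ from both $X^{\langle I\rangle}$ and $X^I$, equivariantly. So $N_I(\bC^d)=\bQ_{\bC^d}\otimes\cB(I)$ for a graded Hodge structure $\cB(I)$, pure of weight $j$ in degree $j$. This defines $\cB(I)$.

In general, cover $X$ by open sets $U$ with \'etale maps $\varphi:U\to\bC^d$. The tuples for which $\varphi(x_i)=\varphi(x_j)$ implies $x_i=x_j$ form an invariant open neighbourhood of the small diagonal in $U^I$. Over it, $U^{\langle I\rangle}$ is the pullback of $(\bC^d)^{\langle I\rangle}$. Hence $N_I(X)|_U\simeq\bQ_U\otimes\cB(I)$, equivariantly. So $N_I(X)$ has strict support $X$, and the isomorphism over one non-empty $U$ extends to $X$. This proves (\ref{KI}).

The perverse Leray spectral sequence of $\pi$ is equivariant, and it degenerates by the decomposition theorem. Now (\ref{fC}) follows from (\ref{KI}), the K\"unneth formula, and the semisimplicity of polarizable pure Hodge structures.
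\end{proof}

\begin{example}\label{B2}
We have $\cB_1=\bQ$. The variety $X^{\langle2\rangle}$ is the blow-up of the diagonal, and $\Sigma_2$ fixes the exceptional divisor pointwise. So $\cB_2=H^{>0}(\bP^{d-1})$, with the trivial action.
\end{example}

\begin{cor}\label{red}
For every $X$ of dimension $d\ge2$, the graded Hodge structure $IH^*((\bC^2)^{[[n]]})$ is a $\Sigma_n$-equivariant direct summand of $\Gr^WIH^*(X^{\langle n\rangle})$.
\end{cor}

\begin{proof}
By (\ref{fC}), $IH^*((\bC^d)^{\langle n\rangle})=\Sym(\cB)_n$ is pure. It is a summand of $\Gr^WIH^*(X^{\langle n\rangle})$, since $H^0(X)=\bQ$.

Let $\Omega\subset(\bC^d)^{\langle n\rangle}$ be the open set where the projection $\bC^d\to\bC^2$ restricts to a closed embedding of the subscheme. Such a subscheme is the graph of $d-2$ functions on its image, so $\Omega$ is a vector bundle over $(\bC^2)^{[[n]]}$. Thus $IH^j(\Omega)=IH^j((\bC^2)^{[[n]]})$, which is pure of weight $j$. By the second part of (\ref{wt}), the restriction map $IH^j((\bC^d)^{\langle n\rangle})\to IH^j(\Omega)$ is surjective.
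\end{proof}

\section{Pointed curves and applications}\label{cusp}

In this section $Y=(\bC^2)^{[[n]]}$, and $\cB$ is the sequence of Theorem \ref{tC} for $d=2$.

\subsection{Weighted Hilbert functions}
Fix $g\ge1$, and grade $R=\bC[x,y]$ by $\deg x=2$ and $\deg y=2g+1$. Let $\mathbb G_m$ act on $\bC^2$, and hence on $Y$, with these weights. For a point of $Y$ with underlying ideal $I\subset R$, define its \emph{Hilbert function} by
$$T(m)=\dim R_{\le m}/(I\cap R_{\le m}).$$
Only finitely many functions $T$ occur. Let $Y_T\subset Y$ be the corresponding strata.

These strata satisfy the hypotheses of Proposition \ref{att}, with $G=\Sigma_n$. Indeed, $Y$ is normal and irreducible by \cite{Ha}. Each $T(m)$ is lower semicontinuous, so (a) holds for any total order refining the pointwise order. The fixed locus lies over the origin of $(\bC^2)^n$, so it is projective, and $T$ is locally constant on it. The limit of a point for $s\to0$ is given by the ideal of top degree forms of $I$, which has the same Hilbert function. Finally, the spaces $I\cap R_{\le m}$ form vector bundles on $Y_T$, so the limit map is a morphism there. This gives (b).

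Now put $m=4g+2$. The space $R_{\le m}$ has dimension $3g+4$, with basis
$$1,x,\dots,x^{2g+1},\qquad y,xy,\dots,x^gy,\qquad y^2.$$
Let $\Pi\subset\bP(R_{\le m})$ be the open set of equations in which $y^2$ and $x^{2g+1}$ both occur and which define a smooth affine curve. Such a curve is irreducible of genus $g$, and has a single point at infinity. At this point, $x$ and $y$ have poles of orders $2$ and $2g+1$.

Let $U_{g,n}$ be the variety of curves in $\Pi$ together with $n$ distinct ordered points on them. It is smooth and irreducible, of dimension $n+3g+3$.

\begin{lem}\label{open}
Let $n\ge4g+3$. Then forgetting the curve identifies a dense open $\Sigma_n$-stable subset $U\subset U_{g,n}$ with an open subset of some $Y_T$, contained in $F(\bC^2,n)$.
\end{lem}

\begin{proof}
Let $D\subset F(\bC^2,n)$ be the reduced closed subvariety where the evaluation map $R_{\le m}\to\bC^n$ has a non-zero kernel. On the open subset of $D$ where the kernel is a line, this line defines a morphism to $\bP(R_{\le m})$. Let $D^\circ\subset D$ be the inverse image of $\Pi$, an open subset.

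On a curve $C\in\Pi$, an element of $R_{\le m}$ has a pole of order at most $m<n$ at infinity. If it vanishes at $n$ distinct points of $C$, then it vanishes on $C$, and so it is a scalar multiple of the equation of $C$. Therefore forgetting the curve gives an isomorphism $U_{g,n}\simeq D^\circ$.

Let $T$ be the Hilbert function at the generic point of $D^\circ$, and put $U=D^\circ\cap Y_T$. By semicontinuity, $U$ is open and dense in $D^\circ$. Since $T(m)<\dim R_{\le m}$, we have $Y_T\cap F(\bC^2,n)\subset D$. As $F(\bC^2,n)$ is open in $Y$, it follows that $U$ is open in $Y_T$.
\end{proof}

For a projective variety $M$ with quotient singularities, let $H^i_{\rm tr}(M)\subset H^i(M)$ be the smallest Hodge substructure whose complexification contains $H^{i,0}(M)$.

\begin{thm}\label{tE}
Let $g\geq 1$, $n\ge4g+3$ and $c=n-3g-3$. Let $M$ be a projective $\Sigma_n$-variety with quotient singularities, and let $U_{g,n}\to M$ be a dominant equivariant morphism. Then $H^i_{\rm tr}(M)(-c)$ is an equivariant direct summand of $IH^{i+2c}((\bC^2)^{[[n]]})$.
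\end{thm}

\begin{proof}
Let $U$ be as in Lemma \ref{open}. It has codimension $c$ in $Y$. Choose a smooth projective compactification $\overline U$ to which the morphism to $M$ extends. The pullback $H^i(M)\to H^i(\overline U)$ is injective. The restriction $H^i(\overline U)\to H^i(U)$ has image $W_iH^i(U)$, and its kernel has no $(i,0)$-part. By semisimplicity, every non-zero substructure of $H^i_{\rm tr}(M)$ has a non-zero $(i,0)$-part. So the equivariant pullback $H^i_{\rm tr}(M)\to W_iH^i(U)$ is injective, and Proposition \ref{att} applies.
\end{proof}

Every curve of genus $2$ has an equation $y^2=f(x)$ with $\deg f=5$, so $U_{2,n}$ dominates the coarse moduli space $\Mb_{2,n}$. Hence:

\begin{cor}\label{g2}
For $n\ge11$ and all $i$, the Hodge structure $H^i_{\rm tr}(\Mb_{2,n})(9-n)$ is an equivariant direct summand of $IH^{i+2n-18}((\bC^2)^{[[n]]})$.
\end{cor}

\subsection{Genus one}
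For odd $r\geq 3$, the sign-isotypic part of $H^r(\Mb_{1,r})$ is the Hodge structure $S_{r+1}$, see \cite{CF}, which builds on \cite{De,Ge}. Its only types are $(r,0)$ and $(0,r)$, so it is contained in $H^r_{\rm tr}(\Mb_{1,r})$.

\begin{proof}[Proof of Theorem \ref{tD}]
By Corollary \ref{red}, we may assume that $X=\bC^2$. The assumption on $k$ says that $S_w\ne0$.

We first treat $n=k$, so that $V_\mu$ is the sign representation. There is a dominant $\Sigma_k$-equivariant morphism $U_{1,k}\to\Mb_{1,w-1}$. For odd $k$ it marks the $k$ given points, and for even $k$ it also marks the point at infinity. Theorem \ref{tE}, with $c=k-6$, gives a direct summand
\begin{equation}\label{sgn}
sign_k\otimes S_w(6-k)\subset IH^{2k+w-13}((\bC^2)^{[[k]]})\subset\Sym(\cB)_k .
\end{equation}

Write $\cB=\cB_2\oplus\cB'$, where $\cB'_2=0$. Then
$$\Sym(\cB)=\bigoplus_{a\geq 0}\Sym^a(\cB_2)\odot\Sym(\cB').$$
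By Example \ref{B2}, $\cB_2$ is $\bQ(-1)$ in degree $2$, with the trivial action. So each term with $a>0$ is induced from a representation of a subgroup in which some transposition acts trivially. By Frobenius reciprocity, such a term does not contain the sign representation. Hence the summand (\ref{sgn}) lies in $\Sym(\cB')_k$.

For general $\mu$, put $a=(n-k)/2$. Then
$$\Sym^a(\cB_2)\odot\big(sign_k\otimes S_w(6-k)\big)$$
is a direct summand of $\Sym(\cB)_n=IH^*((\bC^2)^{[[n]]})$, in degree $2a+2k+w-13=j$. It is the tensor product of $S_w(6-k-a)=S_w(6-\frac{n+k}{2})$ with the representation whose Frobenius character is $(h_a\circ h_2)\,e_k$.

The plethysm $h_a\circ h_2$ is the sum of the Schur functions $s_\lambda$ over all $\lambda\vdash2a$ with even parts \cite[I.8, Ex.~6]{Mac}. Subtracting $1$ from each odd part of $\mu$ gives such a $\lambda$, and $\mu/\lambda$ is a vertical strip of size $k$. By Pieri's rule, $s_\mu$ occurs in $(h_a\circ h_2)\,e_k$. This completes the proof.
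\end{proof}

\end{document}
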